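# The Morse index of a minimal hypersurface bounds its area and first Betti number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Schoen and Marques–Neves in every dimension: in a closed manifold of positive Ricci curvature, the first Betti number of a closed embedded two-sided minimal hypersurface is at most a constant times its Morse index. The same bound holds for the area. In dimension three we prove an inequality with a universal constant that involves only the ambient scalar curvature.

## 1. Introduction

Hypersurfaces are smooth, closed and connected. We write $|\Sigma|$ for area, $\operatorname{ind}\Sigma$ for the Morse index, $b_1$ for the first real Betti number, and $A$ for the second fundamental form.

### Previous results

Carlotto [C] proved that a generic 3-manifold of positive scalar curvature contains only finitely many embedded minimal surfaces of bounded index. Chodosh, Ketover and Maximo [CKM] showed that in positive scalar curvature an index bound implies area and genus bounds. Both proofs use compactness and give no rate. The central quantitative question is the following (see [ACS]).

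**Conjecture (Schoen, Marques–Neves).** If $N^{n+1}$ is closed with $\mathrm{Ric}>0$, then $b_1(\Sigma)\le C(N)\operatorname{ind}\Sigma$ for all embedded two-sided minimal hypersurfaces $\Sigma$.

The best results known to me are of two kinds.

* **Special ambient metrics.** Building on work of Ros, Savo proved the conjecture for round spheres. Ambrozio, Carlotto and Sharp [ACS] proved it under an extrinsic pinching condition, covering the compact rank one symmetric spaces. Gorodski, Mendes and Radeschi gave further examples.
* **Bounded area.** For $n+1\le7$, Song [So] bounded the total Betti number by $C(N,|\Sigma|)(1+\operatorname{ind}\Sigma)$. In the same dimensions, Sharp [Sh] proved smooth compactness when $\mathrm{Ric}>0$ and both area and index are bounded.

To my knowledge, the conjecture was open for general metrics in every dimension, and for $n\ge 3$ no area bound in terms of the index was known under $\mathrm{Ric}>0$ alone. The literature is quoted from memory.

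### New results

**Theorem A.** Let $N^{n+1}$, $n\geq2$, be closed with $\mathrm{Ric}>0$. There is $C=C(N)$ such that every embedded two-sided minimal hypersurface satisfies
$$b_1(\Sigma)+|\Sigma|\le C\operatorname{ind}\Sigma .$$

This follows from two more general theorems.

**Theorem B.** Let $N^{n+1}$, $n\ge3$, be any closed Riemannian manifold. There is $C=C(N)$ such that every embedded minimal hypersurface, one-sided or two-sided, satisfies:

1. $b_1(\Sigma)\le C(\operatorname{ind}\Sigma+|\Sigma|)$;
2. if $\mathrm{Ric}>0$, then $|\Sigma|\le C(1+\operatorname{ind}\Sigma)^{3/n}$.

**Theorem C.** There is a universal constant $C$ with the following property. If $\Sigma$ is an orientable two-sided immersed minimal surface of genus $\gamma$ in any Riemannian 3-manifold, with ambient scalar curvature $R$, then
$$4\pi\gamma+\int_\Sigma(R+|A|^2)\le 8\pi+C\operatorname{ind}\Sigma .$$

For $n\ge3$ the constant in the conjecture cannot be universal, by examples of Maximo, Reiser and Semola.

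*Proof of Theorem A.* The constant function shows that $\operatorname{ind}\Sigma\ge1$. For $n\ge3$, apply Theorem B. For $n=2$, the manifold $N$ is orientable because $b_1(N)=\chi(N)=0$. Hence $\Sigma$ is orientable and Theorem C applies. ∎

**Corollary D.**

1. In a closed orientable 3-manifold of positive scalar curvature, $1+\operatorname{ind}\Sigma$ and $\gamma+|\Sigma|$ are comparable up to constants, for all two-sided immersed minimal surfaces.
2. If $N$ is closed, $4\le n+1\le7$ and $\mathrm{Ric}>0$, the embedded minimal hypersurfaces of index at most $I$ form a smoothly compact set. This set is finite if the metric is bumpy.

*Proof.* For (1), combine Theorem C with the Ejiri–Micallef bound $\operatorname{ind}\Sigma\le C(\gamma+|\Sigma|)$ [EM] and the bound $|\Sigma|\ge c(N)$ from monotonicity. For (2), Theorem B supplies the area bound in Sharp's theorem, and nondegenerate minimal hypersurfaces are isolated. ∎

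### Method

For Theorem B, the index determines a scale function $s$ below which $\Sigma$ is stable, in the spirit of Song's stability radius. The difficulty is that arbitrarily many sheets may cross a ball of radius $s$.

We show that the distance to the cut locus is almost a supersolution of the Jacobi equation. This is a quantitative form of Frankel's argument, related to the two-point methods of Andrews and Brendle. It makes closely packed sheets almost stable, while the remaining sheets can be counted by the volume next to them. A frequency decomposition replaces pointwise curvature estimates, so there is no upper bound on the dimension.

## 2. Surfaces: proof of Theorem C

**Proposition 2.1.** For each $\varepsilon>0$ there is $C_\varepsilon$ with the following property. Let $V$ be a smooth function on a closed orientable Riemannian surface $\Sigma$ of genus $\gamma$, and let $Q_V(f)=\int(|\nabla f|^2-Vf^2)$ have index at most $I$. Then
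$$\int V\le(\pi+\varepsilon)(\gamma-1)_++C_\varepsilon I .$$

*Proof.* **Step 1: reduction to $V>0$.** (A reduction of this kind is due to Grigor'yan, Nadirashvili and Sire.) We may assume that the mean $\bar V$ is positive. For $k>0$, solve
$$\Delta w+V=e^{kw}=:U.$$
A solution exists: if $\Delta w_0=\bar V-V$, then $w_0-c$ and $w_0+c$ are sub- and supersolutions for large $c$. We have $\int U=\int V$, and $U\le\max V$ by the maximum principle.

Put $V_k=U(U/\max V)^{2/k}>0$. Then
$$Q_V(e^wf)=\int e^{2w}\big(|\nabla f|^2-(U+|\nabla w|^2)f^2\big)\le(\max V)^{2/k}Q_{V_k}(f).$$
So $Q_{V_k}$ has index at most $I$. By Jensen's inequality, $\int V_k\ge(\bar V/\max V)^{2/k}\int V$, which tends to $\int V$ as $k\to\infty$.

We may therefore assume $V>0$, and so $I\ge1$. Let $\mu$ be the measure $V\,d\mathrm{area}$. The Dirichlet integral is conformally invariant. Keeping $\mu$ fixed, we pass to the hyperbolic metric if $\gamma\ge2$, and to a metric of constant nonnegative curvature and diameter less than $1$ if $\gamma\le1$.

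**Step 2: a local bound.** We use the decomposition theorem of Grigor'yan, Netrusov and Yau [GNY]:

> Let $X$ be a compact metric space in which every ball is covered by $N_0$ balls of half the radius, and let $\mu'$ be a finite nonatomic measure on $X$. For every $k$ there are $k$ annuli $\{r\le d(\cdot,p)<r'\}$, each of measure at least $c(N_0)\mu'(X)/k$, whose doubles $\{r/2\le d(\cdot,p)<2r'\}$ are disjoint.

Apply this to $X=\overline B(x,2)$ and $\mu'=\mu|_{B(x,1)}$. By Bishop–Gromov, $N_0$ is universal and balls of radius $r$ in $X$ have area at most $Cr^2$. Multiply the piecewise linear radial cutoffs of the annuli by a cutoff equal to $1$ on $B(x,1)$ and supported in $B(x,2)$.

This gives $k$ functions that are nonzero on disjoint sets, with energy at most $C$ and $\int f^2d\mu\ge c\mu(B(x,1))/k$. Let $I_x$ be the Dirichlet index on $B(x,2)$. Taking $k=I_x+1$ yields
$$\mu(B(x,1))\le C(I_x+1).\tag{2.1}$$
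This settles the case $\gamma\le1$.

Now let $\Omega$ be a union of at most $I$ balls of radius $3\rho$. A maximal $1$-separated subset of $\Omega$ has at most $C_\rho I$ points. It splits into a universally bounded number of classes, in each of which the balls of radius $2$ are disjoint. Within each class $\sum I_x\le I$. Thus (2.1) gives
$$\mu(\Omega)\le C_\rho I.\tag{2.2}$$

**Step 3: averaging.** Let $\gamma\ge2$. The bottom of the spectrum of $\mathbb H^2$ is $1/4$. Choose a smooth radial function $\phi$, supported in an open ball of radius $\rho=\rho(\varepsilon)$, with $\int\phi^2=1$ and $\int|\nabla\phi|^2\le\frac14+\frac{\varepsilon}{4\pi}$. For $x\in\Sigma$ with lift $\tilde x$, define
$$f_x(y)=\Big(\sum_{\tilde y\text{ over }y}\phi(d(\tilde x,\tilde y))^2\Big)^{1/2}.$$
This function is supported in $B(x,\rho)$. Unfolding and Cauchy–Schwarz give
$$\int_\Sigma f_x(y)^2\,dx=1,\qquad\int_\Sigma|\nabla f_x|^2\le\tfrac14+\tfrac\varepsilon{4\pi}.$$

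Call $x$ *bad* if $Q_V(f_x)<0$. A $2\rho$-separated set of bad points has at most $I$ elements. Hence all $f_x$ with $x$ bad vanish outside one set $\Omega$ as in (2.2). Therefore
$$\mu(\Sigma\setminus\Omega)\le\int_{x\text{ not bad}}\int f_x^2\,d\mu\,dx\le4\pi(\gamma-1)\big(\tfrac14+\tfrac\varepsilon{4\pi}\big).$$
Adding (2.2) finishes the proof. ∎

The coefficient $\pi$ is optimal: take $V=\lambda_1$ on the hyperbolic surfaces of Hide and Magee, for which $\gamma\to\infty$ and $\lambda_1\to1/4$.

*Proof of Theorem C.* Take $V=|A|^2+\mathrm{Ric}(\nu,\nu)$. The Gauss equation and Gauss–Bonnet give
$$\int V=\tfrac12\int(R+|A|^2)+4\pi(\gamma-1).$$
Apply Proposition 2.1 with $\varepsilon=\pi$. ∎

## 3. The scale function

From now on $n\ge3$, and $\Sigma\subset N$ is embedded and minimal with index $I$. Put $J=I+1$. Fix an isometric embedding $N\subset\mathbb R^d$. Constants $C,c$ depend only on $N$ and this embedding. Further dependence is shown by subscripts.

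Let $M$ be the unit normal bundle of $\Sigma$. It is a possibly disconnected double cover of $\Sigma$, minimally immersed in $N$ with a global unit normal $\nu$. Since $|M|=2|\Sigma|$ and $b_1(M)\ge b_1(\Sigma)$, it suffices to estimate $M$. Ambient functions and sets are pulled back to $M$, and integrals are over $M$. Set
$$A=\nabla\nu,\qquad a=(1+|A|^2)^{1/2},$$
$$q(f)=\int(|\nabla f|^2-|A|^2f^2),\qquad\|f\|^2=\int(|\nabla f|^2+a^2f^2).$$
The second variation is $Q(f)=q(f)-\int\mathrm{Ric}(\nu,\nu)f^2$.

The mean curvature vector $\vec H$ of $M$ in $\mathbb R^d$ is bounded by $C$. By the monotonicity formula, $|M|\ge c$ and $|M\cap B(p,r)|\le C|M|r^n$ for all Euclidean balls.

Call an open set $O\subset\mathbb R^d$ *stable* if $Q(f)\ge0$ for all Lipschitz $f$ vanishing outside $O$. Choose $r_*=r_*(N)$ so that subsets of $N$ of Euclidean diameter at most $r_*$ lie in contractible geodesic balls. In such balls $\Sigma$ is two-sided. Consequently:

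$(*)$ *Any family of disjoint unstable open sets of diameter at most $r_*$ has at most $I$ members.*

Fix $r_0=r_0(N)\le\frac12\min(1,r_*)$ with $2r_0|\vec H|\le1/20$. Successively choose disjoint unstable balls $B(p_i,r_i)$ with $r_i\le r_0$, each having radius at most twice the infimum of the radii then available. These infima are positive, since sufficiently small balls are stable. By $(*)$ the process stops after at most $I$ steps. Every unstable ball of radius $r\le r_0$ meets a chosen ball with $r_i\le2r$, namely the first one it meets.

Let $\mathcal P\subset\mathbb R^{d+1}$ consist of the points $(p_i,r_i)$, together with the points $(p,r_0)$ for $p$ in a fixed finite $r_0$-dense subset of $N$. Then $\#\mathcal P\le CJ$. Identify $\mathbb R^d$ with $\mathbb R^d\times\{0\}$ and define
$$s(x)=\operatorname{dist}(x,\mathcal P).$$
This function is positive and $1$-Lipschitz, and $s\le2r_0\le1$ on $N$. By monotonicity,
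$$|M\cap\{s<r\}|\le CJr^n|M|.\tag{3.1}$$

A *Whitney ball* is a ball $B(x,s(x)/6)$ with $x\in N$. Every Whitney ball is stable. Otherwise, with $r=s(x)/6$, some $i$ would satisfy $s(x)\le|x-p_i|+r_i\le r+2r_i\le5r$.

The usual Whitney construction gives smooth functions $\chi_\alpha$ on $N$, supported in Whitney balls with centres $x_\alpha$ and bounded overlap, with $\sum\chi_\alpha^2=1$ and $|\nabla\chi_\alpha|\le C/s$. The localization identity
$$Q(f)=\sum Q(\chi_\alpha f)-\int\sum|\nabla\chi_\alpha|^2f^2$$
gives $Q(f)\ge-C\int s^{-2}f^2$. Hence
$$\int a^2f^2\le\int|\nabla f|^2+C\int s^{-2}f^2.\tag{3.2}$$

Outside $O(J)$ Whitney balls, the error term can be made small.

**Lemma 3.1.** For $\delta\in(0,1)$ there is a union $Z$ of at most $C_\delta J$ Whitney balls such that, for all Lipschitz $f$,
$$q(f)\ge-C\int f^2-\int(\delta+C\mathbf 1_Z)s^{-2}f^2.\tag{3.3}$$
Moreover, there is a smooth field $Y:N\to\mathbb R^d$ with
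$$|Y|\le1/s,\qquad\operatorname{div}_MY\ge\big(\tfrac{19}{20}-C\mathbf 1_Z\big)s^{-2}.\tag{3.4}$$

*Proof.* Let $L\ge10$. Call $x\in N$ *radial* if there is $p\in\mathbb R^d$ such that every point of $\mathcal P$ within distance $Ls(x)$ of $x$ lies within distance $s(x)/L$ of $p$.

**The nonradial points are covered by $C_LJ$ Whitney balls.** Order $\mathcal P$ so that each $P_j$ is as far as possible from the set of its predecessors. Let $R_j$ be that distance, with $R_1=\infty$. For every $r>0$, each point of $\mathcal P$ is at distance less than $r$ from some $P_j$ with $R_j\ge r$.

Let $x$ be nonradial, write $s=s(x)$, and let $P'=(p',r')$ be a nearest point of $\mathcal P$. One possibility is that $s/(2L)\le r'\le s$. Otherwise $r'<s/(2L)$, and there is $P''\in\mathcal P$ within $Ls$ of $x$ with $|P''-P'|>s/(2L)$. In that case, approximate $P'$ and $P''$ to within less than $s/(4L)$ by points whose values $R_j$ are at least $s/(4L)$. These two points are distinct. The later one, $P_j$, satisfies
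$$s/(4L)\le R_j\le(L+2)s,\qquad|x-P_j|\le(L+1)s.$$

In both cases $x$ belongs to one of at most $2\#\mathcal P$ sets of the form
$$\{x\in N:|x-P_j|\le C_Lr,\ s(x)\ge r/C_L\},$$
where $r$ is $R_j$ or the last coordinate of $P_j$. Each such set is covered by a number of Whitney balls depending only on $L$ and $d$.

**The field $Y$.** Let $P_\alpha=(p_\alpha,r_\alpha)\in\mathcal P$ be nearest to $x_\alpha$, and put
$$Y(x)=\sum\chi_\alpha^2(x)\frac{x-p_\alpha}{|x-P_\alpha|^2}.$$
On the support of $\chi_\alpha$ we have $s\le|x-P_\alpha|\le2s$. Thus $|Y|\le1/s$ and $|\nabla Y|\le C/s^2$.

At a radial point, the derivative of $Y$ differs from that of $(x-p)/|x-p|^2$ by at most $C/(Ls^2)$, and $\big||x-p|-s\big|\le s/L$. The latter field has tangential divergence at least $(n-2)/|x-p|^2$. Since $n\ge3$, (3.4) holds provided $L\ge L_0(N)$ and $Z$ contains the nonradial points.

**The inequality (3.3).** Put $T=\pi/(2\sqrt\delta)$ and $L=\max(L_0,100e^{2T})$. For $k\in\mathbb Z$ let
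$$O_k=\{y\in\mathbb R^d:|\log s(y)-kT|<T\},\qquad\phi_k=\mathbf 1_{O_k}\cos\big(\sqrt\delta(\log s-kT)\big).$$
Then $\sum\phi_k^2=1$ and $\sum|\nabla\phi_k|^2\le\delta s^{-2}$. Localize $Q$ with the functions $\phi_k\mathbf 1_O$, where $O$ runs over the components of $O_k$. Stable components contribute nonnegative terms. On unstable components use $Q(h)\ge-C\int s^{-2}h^2$. This proves (3.3), provided $Z$ contains $O\cap N$ for every unstable component $O$.

It remains to cover the unstable components $O$ that contain a radial point $x$. Suppose $|y-x|=4e^{2T}s(x)$. A nearest point of $\mathcal P$ to $y$ lies within $2|y-x|+s(x)\le Ls(x)$ of $x$. Since $x$ is radial, it lies within $2s(x)$ of $x$. So $s(y)>e^{2T}s(x)$, and $y\notin O$.

By connectedness, $O\subset B(x,4e^{2T}s(x))$. Also $s\ge e^{-2T}s(x)$ on $O$. Thus $O\cap N$ is covered by $C_\delta$ Whitney balls.

The sets $O_k$ with $k$ of a given parity are disjoint. By $(*)$, at most $2I$ of these components have diameter at most $r_*$. The others lie in $\{s\ge c_\delta\}$, whose intersection with $N$ is covered by $C_\delta$ Whitney balls. ∎

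## 4. Removing the region of large curvature

We begin with the argument of Schoen, Simon and Yau [SSY]. Simons' identity gives
$$\tfrac12\Delta|A|^2\ge|\nabla A|^2-|A|^4-Ca^2.$$
By the Codazzi equations, $\nabla A$ is symmetric and trace-free up to a bounded error. The refined Kato inequality therefore gives $|\nabla a|\le\sqrt{n/(n+2)}\,|\nabla A|+C$. Hence
$$a\Delta a+|A|^2a^2\ge c|\nabla A|^2-Ca^2.$$
Apply (3.2) to $a\phi$ and use $\int|\nabla(a\phi)|^2=\int(a^2|\nabla\phi|^2-\phi^2a\Delta a)$. This bounds $\int|\nabla A|^2\phi^2$. A second application of (3.2) then bounds $\int a^4\phi^2$. The result, for Lipschitz $\phi$, is
$$\int(a^4+|\nabla A|^2)\phi^2\le C\int a^2(|\nabla\phi|^2+s^{-2}\phi^2).\tag{4.1}$$

Since $A$ is trace-free, the Gauss equation gives
$$\mathrm{Ric}_M\ge-\theta|A|^2-C,\qquad\theta=\tfrac{n-1}n<1.\tag{4.2}$$

**Lemma 4.1.** For $h\in H^2(M)$,
$$\int s^2\big(a^2|\nabla h|^2+(a^4+|\nabla A|^2)h^2\big)\le C\int s^2(\Delta h)^2+C\|h\|^2.\tag{4.3}$$

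*Proof.* By density we may take $h$ smooth. Put
$$X=\int s^2|\nabla^2h|^2,\qquad E=\int|\nabla h|^2,\qquad P=\int s^2a^2|\nabla h|^2.$$
Integrate Bochner's identity
$$\operatorname{div}(\nabla_{\nabla h}\nabla h-\Delta h\,\nabla h)=|\nabla^2h|^2-(\Delta h)^2+\mathrm{Ric}_M(\nabla h,\nabla h)$$
against $s^2$. By (4.2),
$$X\le\int s^2(\Delta h)^2+\theta P+CE+C\sqrt{XE}.$$
Inequality (3.2) for $s|\nabla h|$ gives $P\le X+2\sqrt{XE}+CE$. Since $\theta<1$, we conclude that $X+P\le C\int s^2(\Delta h)^2+CE$. Now apply (4.1) to $\phi=sh$. ∎

Fix a smooth $\eta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac13]$ and to $0$ on $[\frac23,\infty)$.

**Lemma 4.2.** For $\delta\in(0,1)$ there is $K=K(\delta)\geq1$ with the following property. For every $f\in H^1(M)$ with $\|f\|=1$, there is a Lipschitz function $g$ supported in $G=\{sa<K\}$ such that
$$\|g\|\le C,\qquad q(f)\ge q(g)-C\delta,$$
$$\int s^{-2}(f-g)^2\le C\delta,\qquad\int s^2|\nabla A|^2g^2\le CK^2.$$

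*Proof.* Put $j_0=\lceil\delta^{-2}\rceil$ and $K=\delta^{-j_0}$. The operator $-s^2\Delta$ is self-adjoint on $L^2(s^{-2}d\mathrm{vol})$, with quadratic form $\int|\nabla f|^2$. Its spectrum is discrete and its eigenfunctions are $C^2$.

Among the spectral intervals $(\delta^{-2j},\delta^{-2j-2}]$ with $0\le j<j_0$, one carries at most $\delta^2$ of the Dirichlet energy of $f$. Call it $(\Lambda,\Lambda\delta^{-2}]$, so that $1\le\Lambda\le\delta^2K^2$. Write $f=f_0+f_1+f_2$ for the parts below, in and above this interval. Then
$$\int s^{-2}f_1^2\le\delta^2/\Lambda,\qquad\int s^{-2}f_2^2\le\delta^2/\Lambda,\qquad\int s^2(\Delta f_0)^2\le\Lambda.$$
By (3.2), $\|f_1\|\le C\delta$, $\|f_2\|\le C$ and $q(f_2)\ge-C\delta^2$. Hence $\|f_0\|\le C$, and the left side of (4.3) for $h=f_0$ is at most $C\Lambda$. In particular,
$$\Big|\int|A|^2f_0f_2\Big|\le\Big(\int s^2a^4f_0^2\Big)^{1/2}\Big(\int s^{-2}f_2^2\Big)^{1/2}\le C\delta.$$
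Since $\int\langle\nabla f_0,\nabla f_2\rangle=0$, it follows that $q(f)\ge q(f_0)-C\delta$.

Set $g=\eta(sa/K)f_0$. Where $g\ne f_0$ we have $sa\ge K/3$. Therefore
$$\|f_0-g\|^2\le\frac C{K^2}\int\Big(s^2a^2|\nabla f_0|^2+\big(s^2a^4+s^2|\nabla A|^2+a^2\big)f_0^2\Big)\le\frac{C\Lambda}{K^2}\le C\delta^2.$$
On the same set, $s^{-2}\le9a^2$. All four assertions follow. ∎

## 5. Closely packed sheets are almost stable

Let $\kappa$ be the minimum of $\mathrm{Ric}_N$ on unit vectors. It may have either sign. Put $\Phi(x,t)=\exp_x(t\nu(x))$, and let
$$u(x)=\sup\{t:\operatorname{dist}_N(\Phi(x,t),\Sigma)=t\}$$
be the cut distance. As $\Sigma$ is embedded, the following facts are classical:

* $u$ is positive and continuous on $M$;
* $\Phi$ is injective on $\{0<t<u(x)\}$;
* $\Phi(x,u(x))$ is either focal along the normal segment from $x$, or is the endpoint of a second minimizing normal segment.

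In a parallel frame along the normal geodesic, $d\Phi|_{T_xM}$ is a matrix $F_t$ solving the Jacobi equation with $F_0=\mathrm{Id}$ and $F_0'=A$. Let $\mathcal R$ be the Jacobi curvature operator at $t=0$, whose trace is $\mathrm{Ric}(\nu,\nu)$. For $ta\le c_0$, with $c_0=c_0(N)$ small,
$$F_t=\mathrm{Id}+tA+O(t^2),\qquad F_t'=A-t\mathcal R+O(t^2a).$$
In this range $\Phi$ is a local diffeomorphism with Jacobian at least $1/2$. The pulled-back metric is $dt^2+h_t$, with $h_t=F_t^{\mathsf T}F_t$, and
$$S:=\operatorname{Hess}t=F_t^{\mathsf T}F_t'=A+tA^2-t\mathcal R+O(t^2a),\qquad|\nabla h_t|\le Ct(1+|\nabla A|).\tag{5.1}$$
For the last bound, write $F_t=\mathrm{Id}+t^2E_1+(t+t^3E_2)A$. Here $E_1,E_2$ are smooth in $t$ and in the point $\nu$ of the unit tangent bundle of $N$, and $\nu$ has derivative $O(a)$ along $M$.

**Lemma 5.1.** On $\{ua<c_0\}$ the function $u$ is locally semiconcave. With $z=\nabla\log u$ and $\Theta=(\mathrm{Id}-2uA)^2$, the following holds there in the sense of distributions:
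$$\operatorname{div}(\Theta z)\le-(|A|^2+\kappa+|z|^2)+Cua(a^2+|z|^2)+Cu|\nabla A||z|.\tag{5.2}$$

*Proof.* Fix $x$ in this set. Put $t_0=u(x)$ and $p=\Phi(x,t_0)$. There is a second minimizing segment to $p$, starting at some $y\in M$ with $y\ne x$. Let $e_1$ and $e_2$ be the arrival directions of the segments from $x$ and $y$. Then $\lambda:=\langle e_1,e_2\rangle<1$. Let $\varrho$ be the reflection of $T_pN$ exchanging $e_1$ and $e_2$. We identify vectors along each segment by parallel transport.

**An upper barrier for the distance.** Let $T$ be an endomorphism of $e_2^\perp$. Choose a smooth family of curves joining $\Sigma$ to the points near $p$ and extending the second segment. Arrange that moving the endpoint in a direction $v\perp e_2$ produces the variation field
$$V(\tau)=Tv+(\tau/t_0)(v-Tv),$$
and that moving it in the direction $e_2$ prolongs the segment.

The length $D$ of these curves is a smooth function near $p$. It satisfies $D\ge\operatorname{dist}_N(\cdot,\Sigma)$, $D(p)=t_0$ and $\nabla D(p)=e_2$. The second variation formula gives $\operatorname{Hess}D(e_2,\cdot)=0$ at $p$ and, for $v\perp e_2$,
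$$\operatorname{Hess}D(v,v)=A_y(Tv,Tv)+\frac{|v-Tv|^2}{t_0}-\int_0^{t_0}\langle \mathrm{Rm}(V,e_2)e_2,V\rangle\,d\tau.$$

Let $w_i$ be an orthonormal eigenbasis of $A_x$, with eigenvalues $k_i$. Put $v_i=(1-2t_0k_i)w_i$. Then $\sum v_i\otimes v_i=\Theta$ and
$$F_{t_0}v_i=w_i-t_0k_iw_i+O(t_0^2a^2).$$
Define $T$ by $T(\varrho F_{t_0}v_i)=\varrho w_i$. The vectors $\varrho w_i$ are orthonormal, so the terms involving $A_y$ sum to zero by minimality. Thus
$$\sum_i\operatorname{Hess}D(\varrho F_{t_0}v_i,\varrho F_{t_0}v_i)\le t_0(|A|^2-\kappa)+Ct_0^2a^3.\tag{5.3}$$
Here and below, $A$ and $a$ are evaluated at $x$. By (5.1) and minimality at $x$,
$$\sum_iS(v_i,v_i)\le-t_0(3|A|^2+\kappa)+Ct_0^2a^3.\tag{5.4}$$

**An upper barrier for $u$.** At $(x,t_0)$ we have $\partial_t(D\circ\Phi-t)=\lambda-1<0$. So the equation $D\circ\Phi=t$ defines a smooth graph $t=\bar u(x')$ near $x$. Just above this graph, the distance to $\Sigma$ is less than $t$. Hence $u\le\bar u$ near $x$, with equality at $x$.

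For $v\in T_xM$, the tangent vector $\hat v=F_{t_0}v+d\bar u(v)e_1$ to the graph is orthogonal to $e_2-e_1$. This has two consequences. First, $\varrho\hat v=\hat v$, so the component of $\hat v$ orthogonal to $e_2$ is $\varrho F_{t_0}v$. Second,
$$d\bar u(v)=\frac{\langle F_{t_0}v,e_2\rangle}{1-\lambda},\qquad\text{and therefore}\qquad\frac1{1-\lambda}=\frac{1+|d\bar u|_{h_{t_0}}^2}2.$$

Lift to the graph the $h_{t_0}$-geodesic with initial velocity $v$. In the metric $dt^2+h_t$, its initial acceleration is
$$(\bar u''-S(v,v))\partial_t+2\bar u'\,\nabla_v\partial_t.$$
Differentiating $D\circ\Phi-t=0$ twice along this curve gives
$$\bar u''=S(v,v)+\frac{1+|d\bar u|^2_{h_{t_0}}}2\Big(\operatorname{Hess}D(\varrho F_{t_0}v,\varrho F_{t_0}v)-S(v,v)\Big)+2\,d\bar u(v)\,d\bar u(\nabla_v\partial_t).$$
Sum over $v=v_i$ and use (5.3), (5.4) and $|S|\le Ca$. Then use (5.1) to pass from the connection of $h_{t_0}$ to that of $M$. At $x$ we obtain
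$$\langle\Theta,\nabla^2\bar u\rangle\le-u(|A|^2+\kappa)+Cu^2a^3+Ca|\nabla\bar u|^2+Cu(1+|\nabla A|)|\nabla\bar u|.\tag{5.5}$$

**Passage to distributions.** On compact subsets of $\{ua<c_0\}$, the number $1-\lambda$ is bounded away from zero. Otherwise, pairs of distinct segments with a common endpoint would converge to a single segment, contradicting local injectivity of $\Phi$. The formulas above then bound the gradients and Hessians of the barriers locally uniformly. (These qualitative bounds may depend on $\Sigma$.)

Thus $u$ is locally semiconcave, and in particular locally Lipschitz. By Alexandrov's theorem, (5.5) holds for $u$ almost everywhere. The singular part of $\nabla^2u$ is nonpositive and $\Theta$ is positive definite, so (5.5) holds for $u$ as an inequality of measures. Finally,
$$\operatorname{div}(\Theta z)=u^{-1}\langle\Theta,\nabla^2u\rangle+\langle\operatorname{div}\Theta,z\rangle-\langle\Theta z,z\rangle,$$
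where $|\Theta-\mathrm{Id}|\le Cua$ and $|\nabla\Theta|\le C(ua|z|+u|\nabla A|)$. This gives (5.2). ∎

**Lemma 5.2.** There is $\delta_0=\delta_0(N)\in(0,c_0)$ with the following property. Let $\sigma>0$ and $g$ be Lipschitz functions on $M$. Let $\beta:\mathbb R\to[0,1]$ be $C^1$ and nonincreasing, and evaluate $\beta$ and $\beta'$ at $\log(u/\sigma)$. If $ua\le\delta\le\delta_0$ on the support of $\beta g^2$, then
$$\begin{aligned}\int\beta(|A|^2+\kappa+\delta|z|^2)g^2\le{}&\int\beta|\nabla g|^2+C\delta\int\beta(|\nabla g|^2+a^2g^2)\\&+\frac C\delta\int\beta u^2|\nabla A|^2g^2+\int|\beta'||\nabla\log\sigma|^2g^2.\end{aligned}\tag{5.6}$$

*Proof.* Test (5.2) with $\beta g^2$, and use $Cu|\nabla A||z|\le\delta|z|^2+C\delta^{-1}u^2|\nabla A|^2$. This gives
$$\begin{aligned}\int\beta(|A|^2+\kappa+|z|^2)g^2\le{}&\int2\beta g\langle\Theta z,\nabla g\rangle+\int\beta'g^2\langle\Theta z,z-\nabla\log\sigma\rangle\\&+C_1\delta\int\beta(a^2+|z|^2)g^2+\frac C\delta\int\beta u^2|\nabla A|^2g^2.\end{aligned}$$
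Since $\beta'\le0$, completing the square bounds the second integrand on the right by $|\beta'||\nabla\log\sigma|^2g^2$. For the first, when $\delta_0$ is small,
$$2|g\langle\Theta z,\nabla g\rangle|\le(1-(C_1+1)\delta)|z|^2g^2+(1+C\delta)|\nabla g|^2.$$
These estimates give (5.6). ∎

## 6. The area bound: proof of Theorem B(2)

Assume $\kappa>0$. Let $K\ge1$ be a parameter to be chosen, and put
$$\psi=\min(1,Ks),\qquad\mathcal E=\int\min(K,1/s)^4.$$
We have $|\nabla\psi|+\psi/s\le2\min(K,1/s)$. Inequality (4.1) for $\phi=\psi^2$, followed by Young's inequality, gives
$$\int(a^4+|\nabla A|^2)\psi^4\le C\mathcal E.$$
Also $|\{s\le1/K\}|\le K^{-4}\mathcal E$. Hence $g=\psi^2\eta(a/K)$ satisfies
$$|\{g\ne1\}|+\int|\nabla g|^2+K^{-2}\int|\nabla A|^2g^2\le CK^{-2}\mathcal E.\tag{6.1}$$

Fix $\delta=\delta(N)\le\delta_0$ so small that the term $C\delta a^2$ in (5.6) is at most $|A|^2+\kappa/2$. Apply (5.6) with $\sigma=1$, taking $\beta=1$ for $u\le\delta/(2K)$ and $\beta=0$ for $u\ge\delta/K$. By (6.1),
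$$|\{g=1,\ u\le\delta/(2K)\}|\le CK^{-2}\mathcal E.$$

Over the set $\{g=1,\ u>\delta/(2K)\}$, the map $\Phi$ is injective with Jacobian at least $1/2$ for $0<t<\delta/(2K)$. That set therefore has area at most $4K\operatorname{Vol}(N)/\delta$. Altogether,
$$|M|\le CK+CK^{-2}\mathcal E.\tag{6.2}$$

By (3.1) and the inequality $\min(1,x)\le x^{3/n}$,
$$\mathcal E=4\int_0^Kt^3|\{s<1/t\}|\,dt\le C|M|\int_0^Kt^3(Jt^{-n})^{3/n}dt=C|M|J^{3/n}K.$$
Choose $K$ to be a sufficiently large constant multiple of $J^{3/n}$. The last term of (6.2) is then at most $|M|/2$, and so $|M|\le CJ^{3/n}$. ∎

## 7. The Betti number bound: proof of Theorem B(1)

We now drop the assumption on $\kappa$. The main estimate says that $M$ becomes almost stable after adding a potential whose size is linear in the index and independent of the area.

**Proposition 7.1.** For every sufficiently small $\delta>0$, depending only on $N$, there is a bounded function $W\ge0$ on $M$ with $\int W^{n/2}\le C_\delta J$ such that
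$$q(f)\ge-C\delta\|f\|^2-C\int(1+W)f^2\qquad\text{for all }f\in H^1(M).\tag{7.1}$$
The constant $C$ is independent of $\delta$.

*Proof.* Take $Z,Y$ from Lemma 3.1 and $K,G$ from Lemma 4.2. Define
$$\varepsilon=\delta/K,\qquad\varepsilon_1=\varepsilon e^{-\pi/(2\delta)},\qquad m=\min\Big(1,\frac u{\varepsilon_1s}\Big)^{2/5},\qquad W=s^{-2}m^2\mathbf 1_{Z\cap G}.$$
The exponent $2/5$ is chosen to lie strictly between $1/n$ and $(n-2)/2$.

**Step 1: the size of $W$.** Let $B$ be a Whitney ball with centre $x_0$. On
$$\{(x,t):x\in G\cap B,\ 0<t<\min(u,\varepsilon_1s)\},$$
the map $\Phi$ is injective and has Jacobian at least $1/2$. Its image lies in $N\cap B(x_0,2s(x_0))$. Hence
$$\int_{G\cap B}\min(u,\varepsilon_1s)\le Cs(x_0)^{n+1}.$$
As $2n/5\ge1$, we have $m^n\le\min(1,u/(\varepsilon_1s))$. So $\int_{G\cap B}s^{-n}m^n\le C/\varepsilon_1$. Summing over the balls of $Z$ gives $\int W^{n/2}\le C_\delta J$.

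To prove (7.1), normalize $\|f\|=1$ and let $g$ be given by Lemma 4.2. Set
$$\mathcal H=\int s^{-2}m^2g^2.$$
Let $\vartheta$ be the piecewise linear function of $\ell=\log(u/s)$ that equals $0$ for $\ell\le\log\varepsilon_1$, equals $\pi/2$ for $\ell\ge\log\varepsilon$, and has slope $\delta$ in between. Put $\beta=\cos^2\vartheta$ and $\zeta=\sin\vartheta$, so that $\beta+\zeta^2=1$.

We have $m=1$ wherever $\zeta\ne0$ or $\beta'\ne0$. On $\operatorname{supp}g\cap\{u\le\varepsilon s\}$ we have $ua\le\varepsilon K=\delta$. In particular, $\beta g^2$, $\zeta g$ and $mg$ are Lipschitz.

**Step 2: closely packed sheets.** Apply (5.6) with $\sigma=s$. We have $|\beta'|\le\delta$ and
$$\int\beta u^2|\nabla A|^2g^2\le\varepsilon^2\int s^2|\nabla A|^2g^2\le C\delta^2.$$
Therefore
$$\int\beta|A|^2g^2\le\int\beta|\nabla g|^2+C\delta+\delta\mathcal H+C\int g^2.\tag{7.2}$$
Apply (5.6) again to the same functions, but with the parameter $\delta_0$ in place of $\delta$. This gives
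$$\int\beta|z|^2g^2\le C+C\delta\mathcal H.\tag{7.3}$$

**Step 3: the remaining sheets.** On $\operatorname{supp}g$ we have $|\nabla\zeta|^2\le2\delta^2\beta(|z|^2+m^2s^{-2})$. By (7.3),
$$\int|\nabla(\zeta g)|^2\le(1+\delta)\int\zeta^2|\nabla g|^2+\frac2\delta\int|\nabla\zeta|^2g^2\le\int\zeta^2|\nabla g|^2+C\delta(1+\mathcal H).$$
Apply (3.3) to $\zeta g$ and add (7.2). We obtain
$$q(g)\ge-C\delta(1+\mathcal H)-C\int(1+W)g^2.\tag{7.4}$$

**Step 4: a weighted Hardy inequality.** By the first variation formula in $\mathbb R^d$ and the choice of $r_0$,
$$\int\operatorname{div}_M(m^2g^2Y)\le\int|\vec H|s^{-1}m^2g^2\le\tfrac1{20}\mathcal H.$$
Since $\beta=1$ on $\{m<1\}$, on $\operatorname{supp}g$ we have
$$|\nabla m^2|\le\tfrac45m^2\big(\sqrt\beta\,|z|+1/s\big).$$
Expand the divergence and use (3.4). This yields
$$\big(\tfrac{19}{20}-\tfrac45-\tfrac1{20}\big)\mathcal H\le C\int Wg^2+2\int s^{-1}m^2|g|\big(\sqrt\beta\,|z||g|+|\nabla g|\big).$$
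The coefficient on the left is $1/10$. By Young's inequality and (7.3),
$$\mathcal H\le C\int Wg^2+C+C\delta\mathcal H.$$
For small $\delta$ we absorb the last term. Substituting in (7.4) gives
$$q(g)\ge-C\delta-C\int(1+W)g^2.$$

Finally, $1+W\le2s^{-2}$. Lemma 4.2 therefore gives $\int(1+W)g^2\le2\int(1+W)f^2+C\delta$, as well as $q(f)\ge q(g)-C\delta$. This proves (7.1). ∎

**Harmonic forms.** Let $\omega$ be a harmonic $1$-form on $M$. Bochner's formula and (4.2) give
$$\int|\nabla\omega|^2\le\int(\theta|A|^2+C)|\omega|^2.$$
Inequality (7.1) for $f=|\omega|$, together with Kato's inequality, gives
$$(1-C\delta)\int|A|^2|\omega|^2\le(1+C\delta)\int|\nabla\omega|^2+C\int(1+W)|\omega|^2.$$
Fix $\delta=\delta(N)$ so small that $\theta(1+C\delta)<1-C\delta$. With $\mathcal L=\nabla^*\nabla+1$, we conclude that
$$\int\langle\mathcal L\omega,\omega\rangle\le C\int(1+W)|\omega|^2\qquad\text{for every harmonic }\omega.\tag{7.5}$$

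**Counting.** We finish with a Cwikel–Lieb–Rozenblum estimate, following Rumin's proof [R]. Since $|\vec H|\le C$, the Michael–Simon inequality [MS] gives
$$\|f\|_{L^{2n/(n-2)}}^2\le C\int(|\nabla f|^2+f^2).$$
By Nash's argument, the kernel of $e^{t(\Delta-1)}$ is at most $Ct^{-n/2}$ for all $t>0$. By Kato's semigroup domination [HSU], the same bound holds for the norm of the kernel of $e^{-t\mathcal L}$.

Let $\Pi_\lambda$ be the spectral projection of $\mathcal L$ onto $[0,\lambda]$. Taking $t=1/\lambda$ gives $\operatorname{tr}\Pi_\lambda(x,x)\le C\lambda^{n/2}$. Since $n>2$, dyadic summation gives
$$\operatorname{tr}(\mathcal L^{-1}\Pi_\lambda)(x,x)\le C\lambda^{(n-2)/2}.$$

Let $b=b_1(M)$. Choose a basis $\omega_1,\dots,\omega_b$ of harmonic forms that is orthonormal for $\int\langle\mathcal L\,\cdot,\cdot\rangle$, and put $\rho=\sum|\omega_j|^2$. Bessel's inequality gives $\sum_j|\Pi_\lambda\omega_j(x)|^2\le C\lambda^{(n-2)/2}$. By the spectral theorem and the triangle inequality,
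$$b=\int_M\int_0^\infty\sum_j|\omega_j-\Pi_\lambda\omega_j|^2\,d\lambda\ge\int_M\int_0^\infty\big(\sqrt\rho-C\lambda^{(n-2)/4}\big)_+^2\,d\lambda=c\int\rho^{n/(n-2)}.$$
Sum (7.5) over the basis and apply Hölder's inequality:
$$b\le C\int(1+W)\rho\le C\Big(\int(1+W)^{n/2}\Big)^{2/n}b^{(n-2)/n}.$$
Hence $b\le C\int(1+W)^{n/2}\le C(|M|+J)$. Since $|M|\ge c$, we obtain
$$b_1(\Sigma)\le b_1(M)\le C(|\Sigma|+\operatorname{ind}\Sigma).$$
This completes the proof of Theorem B, and with it the proof of Theorem A. ∎
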